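# Simultaneously preperiodic points for arbitrary polynomial families in characteristic $p$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider two families of polynomials over a curve in characteristic $p$, each with a marked point, and assume that one of the degrees is not a power of $p$. We determine exactly when the two points are simultaneously preperiodic for infinitely many parameters. The criterion is false in every $p$-power degree. In those degrees we settle the case of Drinfeld modules of generic characteristic, proving the analogue of the Masser–Zannier theorem.

## 1. Introduction

Let $L$ be an algebraically closed field of characteristic $p>0$, let $C$ be a smooth projective irreducible curve over $L$, and let $\Omega$ be an algebraic closure of $L(C)$. A *pair* $(f,a)$ consists of a polynomial $f\in L(C)[x]$ of degree at least $2$ and a point $a\in L(C)$. We write $f^n$ for the $n$-th iterate. Let $\operatorname{Prep}(f,a)$ be the set of $t\in C(L)$ at which $f$ and $a$ are regular, $f_t$ has full degree, and $a(t)$ is preperiodic for $f_t$.

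The pair is *active* if the functions $f^n(a)$ have unbounded degree. By [Be], this excludes only two trivial cases: $a$ is preperiodic for $f$, or the pair is conjugate to a constant pair.

### Previous results

Ghioca [G] proved that $\alpha,\beta\in L$ are both preperiodic for $x^d+\lambda$ for infinitely many $\lambda\in L$ if and only if $\alpha^d=\beta^d$, or $\alpha,\beta\in\overline{\mathbb F}_p$, or $d$ is a power of $p$ and $\alpha-\beta\in\overline{\mathbb F}_p$.

After extensions by Ghioca–Hsia [GH2] and Lee–Nam [LN1], the best result I know is that of Lee and Nam from October 2026 [LN2]. They treat $f(x)+\lambda$ for $f\in\overline{\mathbb F}_p[x]$ with $f-f(0)$ non-additive. There are then infinitely many parameters if and only if $\alpha,\beta\in\overline{\mathbb F}_p$ or $f(\beta)-f(\alpha)$ lies in an explicit finite group $E_f$. All these results require a single family of the shape $f(x)+\lambda$, coefficients in $\overline{\mathbb F}_p$, and constant starting points.

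For Drinfeld modules, Scanlon [S] treated constant families. For families over $\mathbb A^1$, Ghioca and Hsia [GH1] showed that two non-torsion sections with infinitely many common torsion parameters have the same torsion parameters. They obtained a relation between the sections when these are constant.

In characteristic zero, general polynomial families were treated by Baker–DeMarco [BD] and Favre–Gauthier [FG], using complex analysis.

### New results

**Theorem 1.** *Let $(f_1,a)$ and $(f_2,b)$ be active pairs of degrees $d_1,d_2$, where $d_1$ is not a power of $p$. The following are equivalent.*

* **(a)** *$\operatorname{Prep}(f_1,a)\cap\operatorname{Prep}(f_2,b)$ is infinite.*
* **(b)** *$\operatorname{Prep}(f_1,a)$ and $\operatorname{Prep}(f_2,b)$ differ by a finite set.*
* **(c)** *At least one of the following holds.*
  * **(I)** *After conjugating each pair by an affine map over $\Omega$, the points $a,b$ and the coefficients of $f_1,f_2$ lie in a field of transcendence degree one over $\mathbb F_p$.*
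  * **(II)** *There are $m_1,m_2\ge1$ with $d_1^{m_1}=d_2^{m_2}$, and nonconstant $A_1,A_2\in\Omega[x]$, such that for all large $n$*
$$A_1\big(f_1^{m_1n}(a)\big)=A_2\big(f_2^{m_2n}(b)\big).$$

*If $L=\overline{\mathbb F_p(s)}$, they are also equivalent to:*

* **(a′)** *the canonical heights satisfy $\hat h_{f_{1,t}}(a(t))+\hat h_{f_{2,t}}(b(t))\to0$ along some sequence of distinct $t\in C(L)$.*

For constant $f_1,f_2$ this is a dynamical Manin–Mumford theorem for plane curves. For Ghioca's family it gives an explicit answer for arbitrary algebraic marked points.

**Corollary 2.** *Let $f=x^d+\lambda$ with $\lambda\in L(C)\setminus\overline{\mathbb F}_p$, and let $(f,a)$, $(f,b)$ be active.*

1. *If $d$ is not a power of $p$, then (a) holds if and only if $f^i(a)=f^j(b)$ for some $i,j\ge 0$, or both $a$ and $b$ are algebraic over $\mathbb F_p(\lambda)$.*
2. *If $d$ is a power of $p$ and $f(\mu)=\mu$, then (a) holds if and only if $a-\mu$ and $b-\mu$ are algebraically dependent over $\mathbb F_p$.*

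**Corollary 3.** *Let $f\in L[x]$ be any monic polynomial of degree $d\geq2$ prime to $p$, and let $\alpha,\beta\in L$. Both points are preperiodic for $f+\lambda$ for infinitely many $\lambda\in L$ if and only if either $f(\alpha)=f(\beta)$, or $\beta-\alpha\in\overline{\mathbb F}_p$ and $f(x+\alpha)-f(\alpha)\in\overline{\mathbb F}_p[x]$.*

Theorem 1 fails in every $p$-power degree (§7). In those degrees we prove the following.

**Theorem 4.** *Let $f=\theta x+c_1x^p+\dots+c_rx^{p^r}\in L(C)[x]$ with $\theta\in L\setminus\overline{\mathbb F}_p$, and let $(f,a)$, $(f,b)$ be active. Then (a) holds if and only if $\psi_1(a)=\psi_2(b)$ for some nonzero additive $\psi_1,\psi_2\in\Omega[x]$ commuting with $f$.*

We do not treat the case of two non-additive families of $p$-power degree, where [LN2] remains the best result. Nor do we recover the explicit group $E_f$ when $p\mid d$.

### Method

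We regard all local canonical heights of a marked point as one nef b-divisor $g$ on a surface. The Hodge index theorem makes $g$ rigid, while the values of $g$ have unbounded denominators prime to $p$. Together these two facts replace the open mapping theorem.

The b-divisor formalism is as in [BFJ]. The use of bigness and of the Hodge index theorem follows ideas of [Y, YZ, Ca]. Taking polynomial parts of powers of a Böttcher coordinate is a device from [BD].

## 2. Elementary implications and the choice of a surface

We may replace $C$ by a finite cover and conjugate each pair. So we assume each polynomial is in *normal form*:
$$f=\prod_{i=1}^d(x-z_i),\qquad z_1=0,\quad z_i\in L(C).$$
The normal forms of a pair are algebraic over any field of definition of the pair. Hence (I) says that $a$, $b$ and the roots of $f_1,f_2$ generate a field of transcendence degree one over $\mathbb F_p$.

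**(c) implies (b).** Under (I), these elements generate a one-dimensional domain of finite type over $\mathbb F_p$. Evaluation at a point $t$ where they are regular is either injective or has finite image. Accordingly, neither point or both points are preperiodic at $t$. Under (II), for all but finitely many $t$ the $A_i$ specialize to nonconstant polynomials. Then one orbit is finite exactly when the other is.

**(b) implies (a).** We show that $\operatorname{Prep}(f,a)$ is infinite for an active pair. Put $a_n=f^n(a)$; then $\deg a_n\to\infty$ (see §4). Suppose the set is finite. Then all $a_n-a_j$ with $n\ne j$ are units outside a fixed finite set.

For fixed $j\ge1$, the function $y_{n,j}=(a_n-a_0)/(a_j-a_0)$ takes the values $0,1,\infty$ only in that set. Riemann–Hurwitz bounds its separable degree, so its inseparable degree tends to infinity with $n$. Thus $y_{n,1}/y_{n,j}=(a_j-a_0)/(a_1-a_0)$ is a $p^e$-th power for every $e$, and is constant. This contradicts $\deg a_j\to\infty$.

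Clearly (a) implies (a′). **In §§2–6 we assume that (a) or (a′) holds and that (I) fails.** We must prove (II).

We may assume that $L$ has finite transcendence degree over $\mathbb F_p$, since preperiodic parameters are algebraic over a field of definition. Among $a$, $b$ and the roots, choose $y_1\notin L$ and $y_2$ transcendental over $\mathbb F_p(y_1)$. Call an algebraically closed subfield $k\subset L$ *admissible* if $\operatorname{trdeg}(L/k)=1$ and $y_1,y_2$ are algebraically independent over $k$.

**Lemma 5.** *Admissible fields exist, and their intersection is $\overline{\mathbb F}_p$.*

*Proof.* Scale the irreducible relation between $y_1,y_2$ over $L$ so that one coefficient is $1$. Some coefficient $\xi$ is not in $\overline{\mathbb F}_p$. The $y_i$ are independent over every algebraically closed subfield of $L$ omitting $\xi$.

Given $\xi'\in L\setminus\overline{\mathbb F}_p$, let $k$ be a maximal algebraically closed subfield omitting $\xi$ and $\xi'$. Suppose $s,s'\in L$ are algebraically independent over $k$. The fields $\overline{k(s+s'^j)}$, $j=1,2,3$, meet pairwise in $k$. One of them omits both $\xi$ and $\xi'$, contradicting maximality. So $k$ is admissible. ∎

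Fix an admissible $k$. Choose $K$ finitely generated over $k$, with $\overline K=L$, over which $C$, the marked points, the roots, and all their poles are defined. Then $F=K(C)$ is the function field of a surface over $k$.

## 3. Nef b-divisors

A *model* is a smooth projective surface over $k$ with function field $F$. Any two models are dominated by a third through point blow-ups. Let $\mathcal V$ be the set of prime divisors $E$ on all models, identified with their valuations $\operatorname{ord}_E$. By Zariski's theorem these are, up to scaling, the nontrivial valuations of $F/k$ with residue field transcendental over $k$. Each appears after finitely many blow-ups of its centre. In particular $C(K)\subset\mathcal V$.

A *b-divisor* is a function $D:\mathcal V\to\mathbb Q$ whose restriction to each model $S$ is a $\mathbb Q$-divisor $D_S$. It is *Cartier* if it is *determined* on some $S$, meaning that $D_{S'}$ is the pull-back of $D_S$ for every $S'\to S$. It is *nef* if every $D_S$ is nef. For Cartier $D$, it suffices to check this on one determining model.

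Inequalities and maxima are pointwise, and $D^+=\max(D,0)$. For $u\in F^*$, let $\log|u|$ be the b-divisor $E\mapsto-\operatorname{ord}_E u$. It is Cartier and numerically trivial. Put $\log|0|=-\infty$.

We use four elementary facts.

**(F1)** The maximum of two Cartier b-divisors is Cartier, by principalization of ideals. If both are nef, so is their maximum. Indeed, if $D(E)\ge D'(E)$, then $\max(D,D')-D$ is effective and does not contain $E$.

**(F2)** A $\mathbb Q$-valued pointwise limit of nef b-divisors lying between $0$ and a fixed b-divisor is nef.

**(F3)** For a point blow-up $\pi:S'\to S$ with exceptional curve $E$, we have $D_{S'}=\pi^*D_S-(D_{S'}\cdot E)E$. Hence for nef $D,D'$ the numbers $D_S\cdot D'_S$ decrease to a limit $D\cdot D'\ge0$. This pairing is additive and monotone in each argument.

**(F4)** If $D,D'$ are Cartier and $\min(D,D')=0$, their supports are disjoint on any model determining both. (Otherwise blow up a common point.) In particular, suppose $D\ge0$ is Cartier and $\log|u|=0$ wherever $D>0$. If $D(E)>0$, then on any sufficiently high model $u$ is regular along the complete curve $E$. So $\log^+|u|\cdot E=0$, and the residue of $u$ at $E$ lies in $k^*$.

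**Lemma 6 (rigidity).** *Let $D,g\ge0$ be nonzero nef b-divisors with $D\cdot g=0$.*

1. *For some $c\in\mathbb Q_{>0}$, the b-divisor $cg-D$ is Cartier and numerically trivial.*
2. *If $g$ is not Cartier, then $D=cg$.*

*Proof.* Take a model $S$ with $D_S,g_S\ne0$ and an ample divisor $H$ on it. Choose $c$ so that $Z=cg-D$ satisfies $Z_S\cdot H=0$. The Hodge index theorem gives $Z_S^2\le0$.

By (F3), $Z_{S'}^2$ does not increase under a blow-up, and it drops unless $Z$ is pulled back. Its limit is $c^2g^2+D^2\ge0$. So $Z$ is determined on $S$ and $Z_S^2=0$. By the Hodge index theorem, $Z$ is numerically trivial. This proves (1), and also gives $g^2=0$.

By (F1), $Z^+$ is nef and Cartier. Since $0\le Z^+\le cg$, we have $Z^+\cdot g=0$. If $Z^+\ne0$, part (1) applied to $Z^+$ shows that $g$ is Cartier. Otherwise $Z\le0$, and numerical triviality gives $Z=0$. ∎

## 4. The Green divisor and its denominators

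For an active pair $(f,a)$ in normal form over $F$, put
$$a_n=f^n(a),\qquad \Lambda=\max_i\log^+|z_i|,\qquad M_n=\max(\log|a_n|,\Lambda).$$
The b-divisors $\Lambda$ and $M_n$ are nef and Cartier. They are pull-backs of hyperplanes by the maps $[1:z_1:\dots:z_d]$ and $[1:z_1:\dots:z_d:a_n]$.

Where $\log|a_n|>\Lambda$, we have $\log|a_{n+1}|=d\log|a_n|$. Elsewhere $\log|a_{n+1}|\le d\Lambda$. Hence $d^{-n}M_n$ decreases to a $\mathbb Q$-valued function $g\ge0$, and
$$M_n=\max(d^ng,\Lambda),\qquad \log|a_n|=d^ng\ \text{ wherever either side exceeds }\Lambda. \tag{1}$$
The same definitions and formulas apply at any non-archimedean place of any field. In particular, activity means that $g(x)>0$ for some $x\in C(L)$. Every such $x$ is a pole of $a$ or of some $z_i$, so it lies in $C(K)$.

By (F2), $g$ is nef. Applying (F4) to $M_n-\Lambda$ and $M_n-\log|a_n|$ gives $M_n^2=M_n\cdot\Lambda$. Thus $g^2\le d^{-2n}M_n^2\le d^{-n}M_0\cdot\Lambda$ for all $n$, and so
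$$g^2=0.\tag{2}$$

**Lemma 7 (denominators).** *Suppose $g\cdot\Lambda>0$, and let $B\ge0$ be nef and Cartier. There is $\gamma>0$ such that, for every large $n$, there are $E,E'\in\mathcal V$ and an integer $N\ge1$ with:*

1. *$B(E')=NB(E)$;*
2. *$B<\gamma d^{n+1}g$ at both $E$ and $E'$;*
3. *$d^{n+1}\big(Ng(E)-g(E')\big)=p^jr$ for some integers $j\ge0$ and $1\le r\le2d$.*

*In particular, $g$ is not Cartier.*

*Proof.* The last assertion follows from items 1 and 3, since otherwise we could take $B=g$.

Fix a model $S$ which determines $B$ and on which $[1:z_1:\dots:z_d]$ is a morphism. Arrange that the support of $B$, the poles of $a$, and the zeros and poles of the nonzero $z_i$ lie in a simple normal crossings divisor $\Delta$. Choose an integer $\gamma$ with $\gamma\, g\cdot\Lambda>M_0\cdot B$.

Let $S_n\to S$ be a model on which $\iota_n=[1:z_1:\dots:z_d:a_n]$ is a morphism. Summing over its prime divisors,
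$$\sum_E(\gamma\Lambda-B)(E)\,(M_n\cdot E)\ \ge\ d^n(\gamma\, g\cdot\Lambda-M_0\cdot B)\longrightarrow\infty. \tag{3}$$
Positive terms have $\Lambda(E)>0$. For such $E$, choose a root $z$ with $\log|z|=\Lambda$ at $E$, and let $\bar z_i$ be the residue of $z_i/z$.

*Step 1: finding $E$.* We claim that each of the finitely many curves $E$ of $S$ with $\Lambda(E)>0$ makes a bounded contribution to (3).

* If $g(E)>0$, then $\iota_n$ is constant on $E$ for large $n$.
* If $g(E)=0$, then at $E$ we have $\log|a_n|\le\Lambda$ and $\log|a_{n+1}|\le\Lambda<d\Lambda$. So the residue of $a_n/z$ is one of the $\bar z_i$. This leaves finitely many possibilities for $\iota_n|_E$.

Therefore, for large $n$, some $E$ exceptional over $S$ has $\gamma\Lambda(E)>B(E)$ and $M_n\cdot E>0$. Since $E$ is exceptional, all $\bar z_i$ lie in $k$; they include $0$ and $1$. Since $\iota_n|_E$ is nonconstant, $a_n/z$ is a unit at $E$ with nonconstant residue $\psi$. Thus $w=a_{n+1}/z^d$ has the nonzero residue $\prod_i(\psi-\bar z_i)$, and (1) gives
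$$d^{n+1}g(E)=d\Lambda(E).$$

*Step 2: finding a point on $E$.* Starting from $S$, blow up the centre of $E$ until $E$ appears. Then $E\cong\mathbb P^1$ meets the other components of the total transform of $\Delta$ in at most two points. Let $E^\circ$ be the complement of those points in $E$. The functions $a_n/z$ and $w$ are regular at every point of $E^\circ$.

Write $\psi=\psi_0^{p^j}$ with $\psi_0$ separable of degree $e$. By Riemann–Hurwitz, $\psi_0^{-1}\{0,1,\infty\}$ has at least $e+2$ points. So at least $e$ points of $E^\circ$ lie over $\{0,1\}$. One of them, $x$, has ramification index at most $2$. Hence $w|_E$ vanishes at $x$ to order $\nu=p^jr$ with $1\le r\le2d$.

*Step 3: finding $E'$.* Take local parameters $u,y$ at $x$ with $E=\{u=0\}$, and an integer $N>\nu$. Let $E'$ be the monomial valuation with $\operatorname{ord}u=N$ and $\operatorname{ord}y=1$. Then
$$\operatorname{ord}_{E'}w=\nu,\qquad B(E')=NB(E),\qquad -\operatorname{ord}_{E'}z=\Lambda(E')=N\Lambda(E).$$
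At $E'$ we get $\log|a_{n+1}|=dN\Lambda(E)-\nu>\Lambda(E')$. By (1),
$$d^{n+1}g(E')=dN\Lambda(E)-\nu.$$
All three assertions follow. ∎

## 5. Proportionality of the Green divisors

Let $\Lambda_i,M_{i,n},g_i$ be the objects attached to our two pairs. This section makes no assumption on the degrees.

**Proposition 8.** *We have $g_1=cg_2$ for some $c\in\mathbb Q_{>0}$. Moreover, for $i=1,2$, we have $g_i\cdot\Lambda_i>0$ and $g_i$ is not Cartier.*

*Proof.* We first show that $g_1\cdot g_2=0$. Suppose not. Take $s\in K\setminus k$ and put
$$M=M_{1,0}+M_{2,0},\qquad H=\Lambda_1+\Lambda_2+\log^+|s|.$$
Choose a rational $\varepsilon>0$ with $2\varepsilon M\cdot H<g_1\cdot g_2$, and then $n$ with $2^{-n}\le\varepsilon$. The nef Cartier b-divisor $G=d_1^{-n}M_{1,n}+d_2^{-n}M_{2,n}$ satisfies $g_1+g_2\le G\le M$. Therefore
$$(G-2\varepsilon H)^2>0,\qquad (G-2\varepsilon H)\cdot G>0.$$

Work on a model which resolves the maps defining these divisors and which is fibred with generic fibre $C$. By Riemann–Roch, a multiple of $G-2\varepsilon H$ is linearly equivalent to an effective divisor. So for all but finitely many $t\in C(L)$, the closure $Y_t$ of $t$ satisfies $G\cdot Y_t\ge2\varepsilon H\cdot Y_t$.

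Now apply (1) to the specialized pairs at every place of $K(t)/k$, and sum. With heights normalized relative to $k(s)$, this gives
$$G\cdot Y_t\le[K(t):k(s)]\Big(\hat h_{f_{1,t}}(a(t))+\hat h_{f_{2,t}}(b(t))\Big)+\varepsilon H\cdot Y_t.$$
Since $H\cdot Y_t\ge[K(t):k(s)]$, the sum of the two heights is at least $\varepsilon$. This contradicts (a) and (a′). Hence $g_1\cdot g_2=0$.

By Lemma 6(1), $g_1-cg_2$ is Cartier and numerically trivial for some $c>0$. Suppose that $g_i\cdot\Lambda_i=0$ for both $i$. Since $M\le g_1+g_2+\Lambda_1+\Lambda_2$, equation (2) gives $M\cdot g_1=0$. Lemma 6(1) then gives $M^2=0$. But
$$M^2\ge\log^+|y_1|\cdot\log^+|y_2|=[F:k(y_1,y_2)]>0.$$

So by Lemma 7 one of the $g_i$ is not Cartier, and hence neither is. Lemma 6(2) gives $g_1=cg_2$.

Finally, if $g_i\cdot\Lambda_i=0$, then $M_{i,0}\cdot g_i=0$. By Lemma 6(2), $g_i$ would be a multiple of the Cartier b-divisor $M_{i,0}$, which is impossible. ∎

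## 6. Proof of Theorem 1

### The degrees are multiplicatively dependent

Apply Lemma 7 to the first pair with $B=\Lambda_2$. Let $n'$ be the least nonnegative integer with $d_2^{n'}\ge c\gamma d_1^{n+1}$. At $E$ and $E'$ we have $d_2^{n'}g_2>\Lambda_2$, so $d_2^{n'}g_2$ is an integer there by (1). Hence
$$\frac{d_2^{n'}p^jr}{c\,d_1^{n+1}}\in\mathbb Z.$$
Let $\ell\ne p$ be a prime, with $\ell$-adic valuation $v_\ell$. Letting $n\to\infty$ gives
$$v_\ell(d_2)/\log d_2\ \ge\ v_\ell(d_1)/\log d_1.$$
By symmetry, equality holds. Taking $\ell\mid d_1$ shows that $d_1^{m_1}=d_2^{m_2}$ for some $m_1,m_2\ge1$.

Call this common value $d$, and write $d=qm$, where $q$ is a power of $p$ (possibly $1$), $p\nmid m$ and $m>1$. In this section put
$$a_n=f_1^{m_1n}(a),\qquad b_n=f_2^{m_2n}(b).$$

### The two orbits are very close

Choose any positive integers $N_1,N_2$ with $N_1g_1=N_2g_2$. Put
$$g=N_1g_1,\qquad \Lambda=N_1\Lambda_1+N_2\Lambda_2,\qquad P_n=(d^ng-\Lambda)^+.$$
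By (1), $P_n+\Lambda=\max(N_1M_{1,m_1n},\Lambda)$, which is nef and Cartier. Also $a_n^{N_1}/b_n^{N_2}$ is a unit wherever $P_n>0$.

Fix $x_0\in C(L)$ with $g(x_0)>0$. For large $n$, let $\zeta_n\in L^*$ be the value of $a_n^{N_1}/b_n^{N_2}$ at $x_0$. Then $\zeta_{n+1}=\zeta_n^d$, and $\zeta_n\in k$ by (F4). The ratio $N_1/N_2$ and the $\zeta_n$ are determined at $x_0$, independently of the admissible field $k$. By Lemma 5, the $\zeta_n$ are roots of unity. Define
$$u_n=\frac{a_n^{N_1}}{\zeta_nb_n^{N_2}},\qquad R_n(E)=\max\big(0,\operatorname{ord}_E(u_n-1)\big),$$
with $R_n=+\infty$ if $u_n=1$.

**Lemma 9.** *If $g(E)>0$, then $\liminf d^{-n}R_n(E)>0$.*

*Proof. Step 1: a limit at each $E$.* Fix $E$ with $g(E)>0$. Our polynomials are monic, so there is $c_E>0$ such that for large $n$
$$\operatorname{ord}_E(u_{n+1}-u_n^d)\ge c_Ed^n.$$
If $R_n(E)>0$, then $\operatorname{ord}_E(u_n^d-1)=qR_n(E)$, and so $R_{n+1}(E)>0$. If moreover $qR_n(E)<c_Ed^n$, then $R_{n+1}(E)=qR_n(E)$, and this inequality persists because $q<d$. So one of three things holds for all large $n$:

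* $R_n(E)=0$;
* $q^{-n}R_n(E)$ is a finite positive constant;
* $R_n(E)\ge c_Ed^n/q$.

Thus $\rho(E)=\lim q^{-n}R_n(E)$ exists in $\mathbb Z[1/p]\cup\{\infty\}$, and $\rho(x_0)>0$. We must show that $\rho(E)=\infty$.

*Step 2: $\rho/g$ is constant on $\{g>0\}$.* For $\sigma\in\mathbb Q_{>0}$, consider the Cartier b-divisor
$$D_n=\big(\sigma d^{-n}P_n-q^{-n}R_n\big)^++\sigma d^{-n}\Lambda.$$
We claim it is nef. This is clear if $u_n=1$. Otherwise $R_n=\log^+|u_n|-\log|u_n-1|$ is numerically equivalent to $\log^+|u_n|$.

Let $E$ be a curve on a model determining all these divisors. If the first summand of $D_n$ vanishes at $E$, then $D_n\cdot E\ge\sigma d^{-n}\Lambda\cdot E\ge0$. If it does not, then $P_n(E)>0$, so $R_n\cdot E=0$ by (F4). In that case $D_n$ exceeds $\sigma d^{-n}(P_n+\Lambda)-q^{-n}R_n$ by an effective divisor not containing $E$. Hence
$$D_n\cdot E\ge\sigma d^{-n}(P_n+\Lambda)\cdot E\ge0.$$
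This proves the claim.

We have $0\le D_n\le\sigma(g+\Lambda)$. The $D_n$ converge pointwise to the function $D$ equal to $(\sigma g-\rho)^+$ on $\{g>0\}$ and to $0$ elsewhere. So $D$ is nef by (F2). Since $D\le\sigma g$, equation (2) gives $D\cdot g=0$. By Lemma 6(2), $D$ is a multiple of $g$, possibly zero. As $\sigma$ is arbitrary, $\rho=\kappa g$ on $\{g>0\}$ for a single $\kappa\in(0,\infty]$.

*Step 3: $\kappa=\infty$.* If $\kappa$ is finite, it is rational, and $\kappa g$ takes all its values in $\mathbb Z[1/p]$. Lemma 7 then gives, for every large $n$, an integer $1\le r\le2d_1$ with
$$\kappa N_1r/d_1^{n+1}\in\mathbb Z[1/p].$$
This is impossible, since $d_1$ is not a power of $p$. ∎

### From closeness to an identity

For $J\ge1$, let $\Phi_i\in F((1/X))$ be the unique series with leading term $X^{N_iq^J}$ such that
$$\Phi_i(X)^{m^J}=\big(f_i^{m_iJ}(X)\big)^{N_i}.$$
It is given by the binomial series, since $p\nmid m$. Let $A_i$ be its polynomial part.

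**Proposition 10.** *For every sufficiently large $J$, we have $A_1(a_n)=\zeta_n^{q^J}A_2(b_n)$ for all large $n$.*

*Proof.* Let $x\in C(L)$ be one of the finitely many points with $g(x)>0$. By Lemma 9, there is $c'>0$ with $R_n(x)\ge c'd^n$ for all such $x$ and all large $n$.

For large $n$, the series $\Phi_1(a_n)$ and $\Phi_2(b_n)$ converge $x$-adically. The quotient $\Phi_1(a_n)/(\zeta_n^{q^J}\Phi_2(b_n))$ has the same residue as $u_n^{q^J}$, namely $1$. Its $m^J$-th power is $u_{n+J}$. As $p\nmid m$, it differs from $1$ by an element of order $R_{n+J}(x)$. Therefore
$$\operatorname{ord}_x\big(\Phi_1(a_n)-\zeta_n^{q^J}\Phi_2(b_n)\big)\ge d^nq^J\big(c'm^J-g(x)\big).$$
Fix $J$ so that $c'm^J>g(x)$ for all these $x$. The series $\Phi_i-A_i$ contain only negative powers of $X$. So the order of
$$W_n=A_1(a_n)-\zeta_n^{q^J}A_2(b_n)$$
at each such $x$ tends to $+\infty$.

At every other point of $C$, equation (1) gives $\log|a_n|\le\Lambda_1$ and $\log|b_n|\le\Lambda_2$. Thus $W_n$ has a polar divisor of bounded degree, while its order at $x_0$ tends to infinity. Hence $W_n=0$ for large $n$. ∎

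Multiplying $N_1,N_2$ by a common integer makes $\zeta_n=1$ for large $n$. This gives (II) and proves Theorem 1. ∎

## 7. The corollaries, and sharpness

Polynomial parts commute with translation, and translation does not change $\zeta_n$ for large $n$. So Proposition 10 holds for all monic $f_i$. When $f_1=f_2$ we take $m_1=m_2=1$.

**Proof of Corollary 2.** Let $\mu$ be a fixed point of $f$. Translation by $\mu$ gives the normal form $(x+\mu)^d-\mu^d$.

In case (2) this is $x^d$, whose preperiodic points are the elements of $\overline{\mathbb F}_p$. The irreducible plane curve parametrized by $(a-\mu,b-\mu)$ has infinitely many $\overline{\mathbb F}_p$-points exactly when it is defined over $\overline{\mathbb F}_p$. This proves (2).

In case (1), write $d=qm$ as before. The roots of the normal form are $(\omega-1)\mu$ with $\omega^m=1$, and $\lambda=\mu-\mu^d$. So (I) says that $a,b$ are algebraic over $\mathbb F_p(\lambda)$. Sufficiency now follows from Theorem 1.

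Conversely, assume (a) holds and (I) fails. Write $g_2=cg_1$ with $c=N_1/N_2$ in lowest terms. Define
$$Q_1=X^m+\lambda^{1/q},\qquad Q_{j+1}=Q_j^m+\lambda^{1/q^{j+1}},$$
so that $f^J(X)=Q_J(X)^{q^J}$. Fix a large $J$, and let $B_N$ be the polynomial part of $Q_J^{N/m^J}=X^N+\cdots$. Apply Proposition 10 to $(N_1,N_2)$ and to $(mN_1,mN_2)$, and take $q^J$-th roots. We find roots of unity $\xi,\xi'$ such that
$$B_{N_1}(X)-\xi B_{N_2}(Y)\qquad\text{and}\qquad B_{mN_1}(X)-\xi'B_{mN_2}(Y)$$
both vanish at infinitely many points $(a_n,b_n)$.

The first polynomial is irreducible over $\Omega$, because its top part for the weights $(N_2,N_1)$ is the irreducible polynomial $X^{N_1}-\xi Y^{N_2}$. So it divides the second. Its leading coefficient in $Y$ is a root of unity, so the division takes place in $\overline{\mathbb F}_p[\lambda^{1/q^J},X,Y]$.

We claim that *if $c>1$, then $m\mid N_1$.* Give $X,Y,\lambda$ the weights $1,c,d$. The top-weight part of $Q_J(X)$ is $Q_1^{m^{J-1}}$. So the top-weight part of $B_N(X)$ is the polynomial part $T_N$ of $Q_1^{N/m}$. Since $c>1$, the top-weight part of $B_N(Y)$ is $Y^N$. Hence
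$$T_{N_1}(X)-\xi Y^{N_2}\quad\text{divides}\quad Q_1(X)^{N_1}-\xi'Y^{mN_2}.$$
It follows that $Q_1^{N_1}$ is a constant times $T_{N_1}^m$. As $Q_1$ has simple roots, $m\mid N_1$.

Replacing $a$ or $b$ by an iterate, assume $1\le c<d$. Suppose $c>1$. Apply the claim to $(a,b)$ and to $(b,f(a))$, whose ratio is $d/c$. For a prime $\ell\mid m$ this gives
$$v_\ell(m)=v_\ell(c)+v_\ell(d/c)\ge2v_\ell(m),$$
which is absurd. So $c=1$.

Since $Q_J$ is a polynomial in $X^m$ and $m\geq 2$, we have $B_1=X$. Thus $a_n=\xi_nb_n$ for large $n$, with roots of unity $\xi_n$. Then $\xi_n^db_n^d+\lambda=\xi_{n+1}(b_n^d+\lambda)$. Since $\deg b_n\to\infty$, this forces $\xi_{n+1}=\xi_n^d$ and then $\xi_{n+1}=1$. So $a_{n+1}=b_{n+1}$ for large $n$. ∎

**Proof of Corollary 3.** Write $\lambda=\mu-f(\mu)$ and $\nu=\mu-\alpha$. The normal form is $f(x+\nu+\alpha)-f(\nu+\alpha)$, with marked points $-\nu$ and $\beta-\alpha-\nu$. An element of $L[\nu]$ algebraic over $\mathbb F_p(\nu)$ lies in $\overline{\mathbb F}_p[\nu]$. So (I) is exactly the second alternative of the corollary, and sufficiency follows from Theorem 1.

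Suppose (a) holds and (I) fails. For $n\ge1$, both $a_n$ and $b_n$ are monic of degree $d^{n-1}$ in $\lambda$. Proposition 10 applies with $N_1=N_2=q=\zeta_n=1$, and $A_1=A_2$ is linear. So $a_n=b_n$ for large $n$.

For $n\ge1$, the polynomial $(f(X)-f(Y))/(X-Y)$ evaluated at $(a_n,b_n)$ has leading coefficient $d\ne0$. Hence $a_{n+1}=b_{n+1}$ implies $a_n=b_n$. We conclude that $a_1=b_1$, that is, $f(\alpha)=f(\beta)$. ∎

**Sharpness.** Let $d>1$ be a power of $p$, let $\theta\in L\setminus\overline{\mathbb F}_p$, and let $t$ be the coordinate on $C=\mathbb P^1$. Take
$$f_1=x^d+\theta x,\qquad f_2=f_1+x,\qquad a=b=t.$$
Both maps have as preperiodic points the torsion points for $\mathbb F_p[T]$, where $T$ acts by $f_1$. So (a) holds. Condition (I) fails because $\theta$ and $t$ are algebraically independent.

Let $t_0\in L$ have annihilator $(T^N)$. Its $f_1$-orbit is eventually $0$. Its period under $f_2^{m_2}$ is the order of $(1+T)^{m_2}$ modulo $T^N$, which tends to infinity with $N$. Specializing (II) at $t_0$ for large $N$ would give a nonconstant polynomial with more roots than its degree. So (II) fails too.

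## 8. Proof of Theorem 4

A relation $\psi_1(a)=\psi_2(b)$ gives (II), hence (a) by §2, where the degree played no role.

Conversely, assume (a). Scale so that $f$ is monic, of degree $d=p^r$. Fix a common preperiodic parameter $t_0$. Applying a nonzero element of $\mathbb F_p[f]$ to $a$ and $b$, we may assume $a(t_0)=b(t_0)=0$.

Condition (I) fails, because $\theta\in L\setminus\overline{\mathbb F}_p$ and the pairs are active. Make the reductions of §2, choosing $k$ with $\theta\notin k$. Proposition 8 applies, and continues to apply when we enlarge $K$ or pass to a cover of $C$. By symmetry assume $g_2\le g_1=:g$. Use the notation of §4 for $(f,a)$, and put $b_n=f^n(b)$. Then $\log|b_n|\le M_n$.

Regard additive polynomials as elements of the skew field $\Omega((\tau^{-1}))$, where $\tau c=c^p\tau$. Let $[\,\cdot\,]$ denote the part with nonnegative powers of $\tau$. Following Drinfeld and Yu (see [Z, §2]), solving successive Artin–Schreier equations gives
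$$u=1+u_1\tau^{-1}+\cdots\qquad\text{with}\qquad fu=u\tau^r.$$
The coefficients of $u$ and $u^{-1}$ are integral over $\mathbb F_p[\theta,c_1,\dots,c_r]$, so they are regular above $t_0$. Put $U_i=[\tau^iu^{-1}]$. Then $U_i$ is monic of $\tau$-degree $i$, and $\deg_\tau(U_if-\tau^rU_i)<r$.

Call a sequence $(w_n)$ in $\Omega$ *small* if $|w_n|=O(\max(1,|a_n|))$ for each absolute value of $\Omega$ trivial on $L$. Small sequences form an $\Omega$-vector space. For an additive polynomial $V$, the sequence $V(a_n)$ is small only if $\deg_\tau V\le0$.

**Lemma 11.** *For each $N\ge0$ there is $V_N\in\Omega[\tau]$ such that $b_n^{p^N}-V_N(a_n)$ is small.*

*Proof.* By induction on $N$, it suffices to prove this with $U_N(b_n)$ in place of $b_n^{p^N}$. Enlarge $F$ so that it contains the coefficients of $U_0,\dots,U_N$, and take $t_0\in C(K)$. Consider any
$$P(X,Y)=U_N(Y)-\sum_{i\le N}\zeta_iU_i(X),\qquad\zeta_i\in\mathbb F_d,$$
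and put $P_n=P(a_n,b_n)$.

*Step 1: a growth rate.* The polynomial $P(f(X),f(Y))-P(X,Y)^d$ has degree at most $d/p$. Let $B$ be the maximum of $\Lambda$ and of $\log|c|$ over its coefficients $c$. Wherever $d^ng>B$, we have
$$\log|P_{n+1}-P_n^d|<d^{n+1}g. \tag{4}$$
So at each $E$, the quantity $d^{-n}\max(\log|P_n|,M_n)$ is independent of $n$ once $d^ng>B$. It tends to $0$ where $g=0$. Its limit is nef by (F1) and (F2), and lies between $g$ and $p^Ng$. By Lemma 6(2), it equals $\delta g$ for some $\delta=\delta(P)\in[1,p^N]$.

If $\delta=1$, then $(P_n)$ is small. Suppose $\delta>1$. Then
$$\log|P_n|=\delta\log|a_n|\quad\text{wherever }d^ng>B. \tag{5}$$
We will show that $\delta=p^i$ for some $i$, and that $\delta(P-\zeta U_i(X))<\delta$ for some $\zeta\in\mathbb F_d$. Finitely many repetitions then prove the lemma.

*Step 2: rescaling at $t_0$.* Choose an absolute value on $L$, trivial on $k$, with $|\theta|>1$. Let $s\in F$ be a local parameter at $t_0$. The functions involved are convergent power series in $s$ on a small closed disc.

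Over this disc we have the usual additive exponential and logarithm of $f$. The exponential is entire, the logarithm converges near $0$, both are tangent to the identity, and $f^n=\exp_f\circ\,\theta^n\circ\log_f$.

Write $a=\alpha s^e+\cdots$ and $b=\beta s^e+\cdots$, with $e\geq1$ and $(\alpha,\beta)\ne(0,0)$. Choose $\eta$ with $\eta^e=\theta^{-1}$. In every Gauss norm $\|\cdot\|_\rho$,
$$a_n(\eta^ns)\to \mathsf A(s):=\exp_{f_{t_0}}(\alpha s^e),\qquad b_n(\eta^ns)\to\exp_{f_{t_0}}(\beta s^e).$$
Since $\log|b_n|\le M_n$ and nonconstant entire functions are unbounded, $\alpha\ne0$. Also $P_n(\eta^ns)$ converges to an entire function $\mathsf P(s)$. Both $\mathsf A$ and $\mathsf P$ involve only monomials $s^{ep^j}$.

For $\rho\in|L^*|$ and large $n$, the Gauss norm of radius $|\eta|^n\rho$ defines, up to scaling, an element $E_{n,\rho}\in\mathcal V$. The functions defining $B$ are regular at $t_0$. So if $\rho$ is large, then $d^ng=\log|a_n|>B$ at $E_{n,\rho}$ for all large $n$. By (5),
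$$\|\mathsf P\|_\rho=\|\mathsf A\|_\rho^{\delta}\quad\text{for all large }\rho.$$
Comparing slopes in $\log\rho$ gives $\delta=p^i$.

*Step 3: cancelling the leading term.* By (5) and (F4), applied to $(M_n-B)^+$, the residue of $P_n/a_n^\delta$ at $E_{n,\rho}$ lies in $k^*$. So for large $\rho$ there is $\zeta(\rho)\in k^*$ with
$$\|\mathsf P-\zeta(\rho)\mathsf A^\delta\|_\rho<\|\mathsf A^\delta\|_\rho.$$
The value $\zeta(\rho)$ is the residue of the ratio of the coefficients of any monomial dominant at radius $\rho$. Consecutive dominant monomials are both dominant at some radius. Hence $\zeta(\rho)=\zeta$ is independent of large $\rho$.

On the other hand $E_{n,\rho}=E_{n+1,\rho/|\eta|}$, so (4) gives $\zeta(\rho/|\eta|)=\zeta(\rho)^d$. Thus $\zeta\in\mathbb F_d$. Evaluating $P_n-\zeta U_i(a_n)$ at $E_{n,\rho}$, for large $\rho$ and then large $n$, shows that $\delta(P-\zeta U_i(X))<\delta$. ∎

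**A formal endomorphism.** The sequence $(V_{N+1}-\tau V_N)(a_n)$ is the $p$-th power of a small sequence minus a small sequence. So $\deg_\tau(V_{N+1}-\tau V_N)\le1$, and $\Psi=\lim\tau^{-N}V_N$ exists. By linearity,
$$U(b_n)-[U\Psi](a_n)\quad\text{is small for every }U\in\Omega[\tau]. \tag{6}$$
Compare (6) for $U=\tau^Nf$ at index $n$ with (6) for $U=\tau^N$ at index $n+1$. This gives $\deg_\tau\tau^N(f\Psi-\Psi f)\le r$ for all $N$. Hence $\Psi$ commutes with $f$, and so $u^{-1}\Psi u$ has coefficients in $\mathbb F_d$.

Choose $K_0$ finitely generated over $\mathbb F_p$, with $\overline{K_0}=L$, over which $C,f,a,b$ are defined. Property (6) characterizes $\Psi$. So its coefficients are fixed by $\operatorname{Aut}(\Omega/K_0(C))$.

Let $W$ be the group of those automorphisms $\sigma$ that act on $\overline{\mathbb F}_p$ as an integer power $\deg\sigma$ of Frobenius. Put
$$\rho_\infty(\sigma)=\sigma(u)\tau^{\deg\sigma}u^{-1}.$$
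Then $\Psi=\sigma(\Psi)=\rho_\infty(\sigma)\Psi\rho_\infty(\sigma)^{-1}$ for all $\sigma\in W$.

Let $\operatorname{End}(f)$ be the centralizer of $f$ in $\Omega[\tau]$. It is a free $\mathbb F_p[f]$-module of finite rank. Put $\mathcal E=\operatorname{End}(f)\otimes_{\mathbb F_p[f]}\mathbb F_p((f^{-1}))$. Its centralizer $\mathcal B$ in $\Omega((\tau^{-1}))$ is a division algebra with centre $\mathcal E$ [Z, §1.2]. We use Zywina's open image theorem [Z, Theorem 1.2]:

> For a Drinfeld module of generic characteristic over a finitely generated field, $\rho_\infty(W)$ contains an open subgroup of $\mathcal B^\times$.

An open subgroup spans $\mathcal B$ over $\mathbb F_p((f^{-1}))$. So $\Psi$ centralizes $\mathcal B\supset\mathcal E$, and therefore $\Psi\in\mathcal E$.

**Conclusion.** Pass to a cover of $C$ over which $\operatorname{End}(f)$ is defined, and let $\hat h$ be the canonical height of $f$ on $L(C)$. The quotient $\mathcal E/\operatorname{End}(f)$ is compact. By the pigeonhole principle, for each $N$ there are $0\ne\chi\in\mathbb F_p[f]$ and $\psi\in\operatorname{End}(f)$ with
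$$\deg_\tau f^N(\chi\Psi-\psi)<0.$$
Put $y=\chi(b)-\psi(a)\in L(C)$. By (6) with $U=f^N\chi$, the sequence $(f^{n+N}(y))_n$ is small. Hence $\hat h(y)\le d^{-N}\hat h(a)$.

If $f$ is not isotrivial, Baker's theorem [Ba] says that for some $\varepsilon>0$ only finitely many points of $L(C)$ have $\hat h\le\varepsilon$. So $y$ is preperiodic when $N$ is large.

If $f$ is isotrivial, then $f\in L[x]$, since it is in normal form, and $\hat h=\deg$. So $y\in L$ when $N$ is large. Specializing at a common preperiodic parameter where $\psi$ is regular shows that $y$ is preperiodic.

In both cases some nonzero $\chi'\in\mathbb F_p[f]$ kills $y$. Thus $\chi'\psi(a)=\chi'\chi(b)$. Here $\psi\ne0$, because $b$ is not preperiodic. This proves Theorem 4. ∎
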